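\documentclass[12pt,letterpaper,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\pf{\noindent{\bf Proof:} \ }
\def\endpf{$\|$ \bigskip}
\def\np{\medskip\noindent}
\def\tb{\mathrm{tb}}
\def\rot{\mathrm{rot}}
\def\slk{\mathrm{sl}}
\def\Sym{\mathrm{Sym}}
\def\cT{{\cal T}}

\begin{document}
\title{The classification of transverse and Legendrian two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We classify all transverse knots and all Legendrian knots in the standard contact
$3$-sphere whose topological type is a two-bridge knot. Each of them destabilizes to
one with maximal self-linking or Thurston--Bennequin number. Below the maximum, a
transverse knot of a given two-bridge type is determined by its self-linking number. At
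the maximum, the number of transverse knots is given by a product formula in the even
continued fraction. It follows that almost no two-bridge knot is transversally simple,
and that every closed braid representing a two-bridge knot reduces to minimal braid
index by exchange moves and destabilizations. The proof writes a Legendrian knot as a
word in elementary bypasses on the bridge sphere, and finds the relations among these
words by an induction on a compressing disc.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{section:intro}

Throughout, $S^3$ has its standard tight contact structure and knots are oriented.
Bennequin \cite{Be} showed that every transverse knot can be braided. The Transverse
Markov Theorem of Orevkov--Shevchishin \cite{OrS} and Wrinkle \cite{Wr} says that two
closed braids give the same transverse knot exactly when they are related by braid
isotopy and positive (de)stabilization. The problem behind that theorem is to list the
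transverse knots of a given knot type. A knot type is {\em transversally simple} if the
self-linking number $\slk$ is a complete invariant \cite{BW}. Not every knot type is
simple \cite{BM,EH2}, and complete lists are known for very few hyperbolic knots. In
this paper we give the transverse list and the Legendrian list for every two-bridge knot.

A two-bridge knot $K$ bounds a linear plumbing of $2g$ unknotted annuli with
$a_1,\dots,a_{2g}$ full twists. The $a_i$ are nonzero integers, $a_i=1$ means a positive
Hopf band, and the sequence is unique up to reversal. Cut the sequence between every two
neighbors of the same sign, and call the pieces {\em blocks}. The {\em weight} of a block
is the sum of its $|a_i|$. Discard the first block if $a_1<0$, and the last block if
$a_{2g}<0$. Put
\begin{align*}
N&=\text{the product of the weights of the remaining blocks},\\
M&=\#\{i : a_i<0 \text{ and } a_{i+1}<0\}.
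\end{align*}
An empty product is $1$.

\np {\bf Two-Bridge Theorem (TBT):} {\em Let $K$ be a two-bridge knot.
\begin{enumerate}
\item Every transverse knot of type $K$ destabilizes to one with maximal $\slk$. If its
$\slk$ is not maximal, it is determined by $\slk$. The number of transverse knots with
maximal $\slk$ is $\lceil N/4\rceil$ if $(a_1,\dots,a_{2g})$ is a palindrome, and
$\lceil N/2\rceil$ otherwise.
\item Every Legendrian knot of type $K$ destabilizes to one with maximal $\tb$. Those
with maximal $\tb$ have rotation numbers $-M,-M+2,\dots,M$. They are in bijection with
the orbits of the symmetry group of $K$ on an explicit finite set $\Omega$.
\item Two Legendrian knots of type $K$ with the same rotation number and the same
non-maximal $\tb$ are Legendrian isotopic if and only if their positive transverse
push-offs are transversely isotopic and so are their negative transverse push-offs.
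\end{enumerate}}

The set $\Omega$ consists of words modulo three elementary moves, and is defined in
Section \ref{section:I}. It can be listed directly from the $a_i$, but we do not give a
closed formula for its size. We treat knots only, and not two-component links.

For the twist knot $(n,1)$ we get $\lceil n/2\rceil$ transverse knots with maximal $\slk$,
which is the count of Etnyre, Ng and V\'ertesi \cite{ENV}. For $(m,n)$ with $m>n>0$ we get
$\lceil mn/2\rceil$. For the fibered knot $(1,1,-1,1)$, which is $7_6$ or its mirror
image, we get $2$, in agreement with the atlas \cite{CN}. There are two general consequences.

\begin{corollary}
\label{cor:braids}
Every closed braid representing a two-bridge knot can be taken to minimal braid index by
braid isotopy, exchange moves and destabilizations. Every arc-presentation of a two-bridge
knot can be taken to minimal size without stabilizing.
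\end{corollary}

\begin{corollary}
\label{cor:rare}
A two-bridge knot is transversally simple if and only if $N\le2$, or $N\le 4$ and its
sequence is a palindrome. Among two-bridge knots with $c$ crossings, the proportion that
are transversally simple tends to $0$ exponentially in $c$.
\end{corollary}

The proof has two halves. The dividing curve of a convex bridge sphere passes through the
four points of the knot, and so gives an edge of the Farey tessellation. A Legendrian knot
then becomes a word that follows a directed path of Farey edges. In the first half we
simplify such words, and this produces all of the isotopies. In the second half we show
that there are no other isotopies. Here we use no Floer homology or contact homology.
We remove bypasses one at a time along a compressing disc, and show that the word we read
off is well defined up to our moves.

Section \ref{section:background} collects what we need about convex surfaces. The
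isotopies are constructed in Section \ref{section:I} and the invariants in Section
\ref{section:II}. In Section \ref{section:main} we combine them, do the count, and deduce
the corollaries.

\np {\bf Remark:} The TBT was known for $(2,n)$ torus knots and the figure eight knot
\cite{EH1}, and for twist knots \cite{ENV}. The maximal values of $\slk$ and $\tb$ for
two-bridge knots come from \cite{Mu,Ng}. Families of non-simple two-bridge knots were found
with knot Floer homology \cite{OS,Fo}, and F\"oldv\'ari and V\'ertesi \cite{FV} recently
obtained bounds for double twist knots. Dynnikov and Prasolov distinguished Legendrian knots
of type $6_2$ by dividing curves \cite{DP2}, and gave an algorithm that compares any two
given Legendrian knots \cite{DP3}. For the link between Legendrian classification and
monotonic simplification see \cite{DP1,MS}. Our letters are close to the elementary
Legendrian braids of Etnyre and V\'ertesi \cite{EV}. Section \ref{section:II} uses Honda's
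method of following a surface through an isotopy one bypass at a time \cite{Ho2}. The idea
that all relations should come from commuting disjoint bypasses is that of the contact
category; compare \cite{Ti}.

\section{Background on convex bridge spheres.}
\label{section:background}

Fix a smooth two-bridge knot $K$ and a bridge sphere $S$. It divides $S^3$ into a lower
ball $B_-$ and an upper ball $B_+$, each containing two bridges. We call the four points
of $K\cap S$ {\em punctures}.

\np {\bf Slopes and equators:} A {\em slope} is an isotopy class of simple closed curves in
$S-K$ that separate two punctures from the other two. An arc joining two punctures has the
slope of the boundary of its neighborhood. Slopes are the vertices of the Farey
tessellation. The {\em class} of a slope is the partition of the punctures that it defines;
in coordinates it is given by the parities of numerator and denominator. The vertices of a
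Farey triangle lie in the three different classes. Let $d_\pm$ be the slope that bounds a
disc in $B_\pm-K$.

An {\em equator} is an oriented simple closed curve through the four punctures, up to
isotopy. Its four arcs have slopes $u,v,u,v$, where $\{u,v\}$ is a Farey edge. Each Farey
edge carries exactly two equators, which differ in orientation. If $d=\infty$, the least
number of points in which a curve of slope $d$ meets the equator is twice the sum of the
denominators of $u$ and $v$.

\np {\bf Marked knots:} We hold $K$ still and vary the contact structure. A {\em marked
knot} is a positive cooriented tight contact structure on $S^3$ for which $K$ is Legendrian,
up to isotopy through such structures. Let $\Sym$ be the group of isotopy classes of
diffeomorphisms of $(S^3,K)$ that preserve both orientations. By Eliashberg \cite{El},
Legendrian knots of type $K$ are the same as $\Sym$-orbits of marked knots.

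The group $\Sym$ is known \cite{Sa}. There is an involution $\iota$ that preserves $B_\pm$
and every slope, and exchanges the two punctures where $K$ goes up, as well as the two where
it goes down. It generates $\Sym$ unless $(a_i)$ is a palindrome. In that case $\Sym$ is
generated by a map $\rho$ that exchanges $B_-$ with $B_+$, and $\rho^2=\iota$.

We write $S_\pm$ for Legendrian stabilization. Transverse knots are the same as Legendrian
knots modulo $S_-$ \cite{EFM,EH1}. Under this correspondence $\slk=\tb-\rot$, and $S_+$
becomes transverse stabilization.

\np {\bf Bypasses:} We call a bridge sphere {\em convex} if it is transverse to a contact
vector field that is tangent to $K$ near the punctures. Removing a standard neighborhood of
$K$ leaves a convex surface bounded by Legendrian meridians, to which the theory of
\cite{Gi,Ho1} applies. By tightness the dividing set $\Gamma$ of the sphere is connected,
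so it is an equator. It cuts the sphere into discs $R_+$ and $R_-$. A {\em tangle} is a
tight contact structure on $B_-$ or $B_+$ with Legendrian bridges and convex boundary, and
a {\em layer} is the same thing on $S\times[0,1]$ with four vertical strands. Both are taken
up to isotopy through such structures. They can be glued whenever their equators agree.

An attaching arc $\alpha$ avoids the punctures and meets $\Gamma$ in three points. Call the
middle point $\alpha_0$, and let $\alpha_\pm$ be the end reached from $\alpha_0$ through
$R_\pm$. Attach a bypass along $\alpha$ from above. For one cyclic order of the three points
the new dividing set is disconnected, which is impossible in a tight manifold. We orient
dividing curves, either all as $\partial R_+$ or all as $\partial R_-$, so that the other
order is $(\alpha_-,\alpha_0,\alpha_+)$. Let $I$ be the segment of $\Gamma$ from $\alpha_-$
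to $\alpha_0$, and $J$ the segment from $\alpha_0$ to $\alpha_+$. Honda's attachment rule
says that the new equator is obtained by carrying $I$, with its punctures, along $\alpha$
through $R_+$ and inserting it at $\alpha_+$. Equivalently, $J$ is carried through $R_-$ and
inserted at $\alpha_-$. Thus $I$ and $J$ change places in the cyclic order. If the punctures
are forgotten such a bypass is trivial, so any stack of them between two tangles is tight.

We will use the following standard facts.
\begin{enumerate}
\item[(C1)] The layer made by a bypass depends only on the attaching arc. Seen from its top,
it is a bypass attached from below. Bypasses along disjoint arcs commute. If $I$ or $J$
contains no puncture, the bypass is {\em trivial}: its layer is vertically invariant, and the
bypass exists in any invariant collar \cite{Ho1,Ho2}.
\item[(C2)] Let $D\subset B_\pm-K$ be a convex disc with Legendrian boundary on $S$ and at
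least two dividing arcs. An outermost dividing arc lies in a bypass contained in $D$, attached
along an arc through three consecutive points of $\Gamma\cap\partial D$. Removing its layer
leaves a convex disc with one dividing arc fewer \cite{Ho1}. We call this {\em peeling}.
\item[(C3)] An isotopy between two convex bridge spheres, or between two convex discs with
the same Legendrian boundary, can be replaced by a finite sequence of isotopies through convex
surfaces and bypass attachments from either side \cite{Co,Ho2}.
\item[(C4)] A tight ball with convex boundary, containing one unknotted Legendrian arc that
ends on the dividing curve, is obtained from a standard model by stabilizing the arc. The
numbers of positive and negative stabilizations are invariants. This is the classification of
Legendrian unknots \cite{EF,EH1}, since the exterior of the arc is the exterior of such an unknot.
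\item[(C5)] Suppose one of $I,J$ contains a single puncture $x$ and the other contains all the
rest. Then $\alpha$ can be drawn along a meridian about $x$, and the layer is an invariant layer
whose strand through $x$ has been stabilized once \cite{EH1}. The two cases give opposite signs,
and reversing the direction of the strand reverses the sign.
\end{enumerate}

\section{Part One of the TBT.}
\label{section:I}

In this section we describe every marked knot by a word, and use relations between words to
construct isotopies. Products of layers are read from bottom to top.

\np {\bf Letters:} A bypass is a {\em forward slide} of $x$ if $x$ is the only puncture in $I$,
and a {\em backward slide} of $y$ if $y$ is the only puncture in $J$. We may picture a slide with
the equator held still and the puncture travelling along a chord of $R_+$ or of $R_-$. A bypass
that is both is the {\em letter} $X_{xy}$. In it, $x$ overtakes the next puncture $y$.

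\begin{lemma}
\label{lemma:slide}
{\bf (The slide lemma):} The layer of a bypass $\alpha$ is the product of the forward slides of
the punctures of $I$ past $J$, along disjoint arcs close to $I\cup\alpha$. It is also the product
of the backward slides of the punctures of $J$ past $I$, along disjoint arcs close to
$J\cup\alpha$. A slide is the product of one letter for each puncture that is passed.
\end{lemma}

\pf Let $x$ be the last puncture of $I$. Let $\beta$ be the forward slide of $x$ to a point just
beyond $\alpha_+$, along a chord parallel to $\alpha$. Then $\beta$ is disjoint from $\alpha$, and
it is trivial once $\alpha$ has been attached. By (C1) the layer of $\alpha$ equals that of $\beta$
followed by $\alpha$, and after $\beta$ the puncture $x$ has left $I$. Repeat until $I$ has no
punctures. The argument for $J$ is symmetric. Applying the second decomposition to a forward slide,
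or the first to a backward slide, splits it into letters. \endpf

The letter $X_{xy}$ changes the equator by a half twist, always of the same handedness, along its
arc from $x$ to $y$. The slope $u$ of that arc is the {\em pivot} of the letter. The Farey edge
$\{u,v\}$ turns about $u$ to the next Farey edge, in a fixed direction. We record this by an
{\em arrow}, and name the sides so that pivots lie on the right. The three arrows in a Farey triangle
form a cycle. If an equator has cyclic order $(x,y,z,w)$, then $X_{xy}$ and $X_{zw}$ realize the same
arrow and lead to opposite equators. So a product of letters is the same thing as a path of arrows
together with a choice of equator on each Farey edge that it visits.

Start from the cyclic order $(x,y,z,w)$. Commuting two disjoint slides gives
\begin{align}
X_{xy}X_{zw}&=X_{zw}X_{xy},\tag{R1}\\
X_{yz}X_{yw}X_{zw}&=X_{zw}X_{yw}X_{yz},\tag{R2}\\
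\begin{split}
X_{yz}X_{yw}X_{wy}X_{wx}&=X_{wx}X_{wy}X_{yw}X_{yz},\\
X_{yz}X_{xz}X_{zx}X_{wx}&=X_{wx}X_{zx}X_{xz}X_{yz}.
\end{split}\tag{R3}
\end{align}
In (R2), $y$ slides past $z,w$ and $z$ slides past $w$. In (R3), either $y$ and $w$ both slide two
places forward, or $z$ and $x$ both slide two places backward. If we write only unordered pairs, with
a bar for the complementary pair, then (R1) reads $e\bar e=\bar ee$ and (R3) reads
$eff\bar e=\bar effe$. The two decompositions in Lemma \ref{lemma:slide} give the same letters in the
same order, except that they differ by (R1) when $I$ and $J$ each contain two punctures.

Write $\Delta_x$ for either side of (R2). It reverses the equator. The {\em full turns}
\[
F_x=X_{xy}X_{xz}X_{xw},\qquad \bar F_x=X_{wx}X_{zx}X_{yx}
\]
preserve the equator, and by (C5) they are stabilizations of opposite signs. A stabilization can be
slid along $K$, so it may be inserted anywhere as any full turn of the right sign. By (R2),
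$\Delta_x$ can be moved past a letter that does not involve $x$. When it meets a letter that does
involve $x$, a full turn appears:
\begin{equation}
\label{eq:delta}
\begin{aligned}
X_{xy}\Delta_y&=F_xX_{zw}, &\qquad X_{xy}\Delta_x&=\bar F_yX_{zw},\\
\Delta_xX_{yx}&=X_{zw}F_y, &\qquad \Delta_xX_{xw}&=X_{yz}\bar F_w.
\end{aligned}
\end{equation}
Each of these is obtained by substituting one side of (R2).

\np {\bf Caps and words:} A {\em spoke} of $d_\pm$ is a Farey edge that ends at $d_\pm$. An equator
$\Gamma$ on a spoke of $d_-$ meets a curve of slope $d_-$ twice. Let the {\em cap} $C(\Gamma)$ be the
lower tangle with equator $\Gamma$ that is made by gluing two standard models from (C4) along a disc
with one dividing arc. Upper caps are defined in the same way. Everything we prove for lower tangles
holds for upper tangles, by turning $S^3$ over.

\begin{lemma}
\label{lemma:cap}
{\bf (The cap lemma):}
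\begin{enumerate}
\item If two letters lead from $\Gamma$ around a triangle to an equator $\Gamma'$ on the next spoke of
$d_-$, then $C(\Gamma)$ followed by these letters is $C(\Gamma')$.
\item Let a tangle $T$ be a cap followed by letters, and let $x,y$ be the ends of a lower bridge. The
number of letters $X_{xy}$ depends only on $T$.
\end{enumerate}
\end{lemma}

\pf In (1), neither pivot has the class of $d_-$. So the two letters form a slide of one end of a
bridge past both ends of the other bridge. Its attaching arc can be drawn disjoint from the boundary of
the disc with one dividing arc. By (C4) the result is $C(\Gamma')$ with the first bridge possibly
stabilized. When we forget the second bridge the slide becomes trivial, so there is no stabilization.

For (2), forget the other bridge. Letters that involve it become trivial. By (C5), $X_{xy}$ and $X_{yx}$
become stabilizations of opposite signs. Now apply (C4). \endpf

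A {\em lower word} is a product of letters, infinite to the left, whose path begins with a {\em tail}:
it winds around $d_-$, taking two arrows from each spoke to the next. It defines a lower tangle, by
replacing everything before a spoke of the tail with a cap. By Lemma \ref{lemma:cap} the choice of spoke
does not matter, and the tangle is unchanged by a {\em tail move}, which changes the orientations of any
equators before such a spoke. Upper words are defined similarly. A {\em word for $K$} has a tail at each
end, and defines a marked knot.

Every lower tangle $T$ has a word. Take a Legendrian curve $\delta\subset S$ of slope $d_-$ and a convex
disc in $B_--K$ that it bounds. Peel until one dividing arc is left. By (C4), what remains is a cap with
stabilized bridges, that is, a cap followed by full turns. Now put back the peeled layers, using Lemma
\ref{lemma:slide}. We say that the resulting word {\em comes from} $\delta$. It follows that every marked
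knot has a word.

A word is {\em reduced} if no three consecutive arrows lie in one triangle. Such a path never backtracks
in the tree dual to the Farey tessellation. Hence all reduced words for $K$ follow the same path $\gamma$,
the shortest one between the two tails. It takes one or two arrows in each triangle. In the second case we
call the middle Farey edge a {\em corner}. The other Farey edges of $\gamma$ are {\em crossed} by it.

\np {\bf Definition:} Two reduced words are {\em equivalent} if they are related by (R1), (R3) and tail
moves. The set of equivalence classes of reduced words for $K$ is $\Omega$. It is finite, because of the tail
moves. The group $\Sym$ acts on it by acting on equators; $\rho$ also reverses the order of the letters.

\begin{lemma}
\label{lemma:destab}
{\bf (The destabilization lemma):} A word that is not reduced can be changed by {\rm (R2)} and tail moves
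into one that contains a full turn. Hence every marked knot has the form $S_+^aS_-^bW$ with $W$ reduced.
\end{lemma}

\pf Three letters around a triangle involve three pairs of different classes. Either the pairs share a
puncture, and we have a full turn, or they all omit a puncture $x$, and we have $\Delta_x$. In the second
case use a tail move to make some earlier letter involve $x$. Move $\Delta_x$ to the left until it meets such
a letter, and apply (\ref{eq:delta}). Removing the full turn shortens the path by three arrows. No path is
shorter than $\gamma$, so the process ends. \endpf

\np {\bf Shadows:} By (C5), $F_x$ is a positive stabilization for exactly two punctures $p_1,p_2$, at which
$K$ crosses $S$ in the same direction. Call the other two $n_1,n_2$. A letter is {\em essential} if it has the
form $X_{p_in_j}$, and its {\em label} is then the pair $\{p_i,n_j\}$. Note that a full turn contains two
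essential letters if it is $S_+$, and none if it is $S_-$.

A slope is {\em parallel} if it separates the $p$'s from the $n$'s. The slopes $d_\pm$ are not parallel. A
Farey edge is {\em alternating} if neither end is parallel; on its equators the $p$'s and $n$'s alternate. For
each alternating edge, join the two parallel slopes opposite it. This gives a connected graph $\cT$. It is a
tree, because each of its edges is the only one that crosses a certain Farey edge.

Push an equator off the punctures so that the $p$'s fall into $R_-$ and the $n$'s into $R_+$. The slope of the
resulting curve is a vertex of $\cT$, the {\em shadow} of the equator. If the Farey edge has a parallel end,
that end is the shadow. If it is alternating, its two equators have the two opposite vertices as shadows.

\begin{lemma}
\label{lemma:shadow}
{\bf (The shadow lemma):} An inessential letter does not change the shadow. An essential letter begins or ends
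on an alternating edge, and moves the shadow across that edge, with the pivot on the right.
\end{lemma}

\pf An inessential letter is a slide of an $n$ through $R_+$, or of a $p$ through $R_-$, so the moving puncture
does not cross the pushed-off curve. An essential letter has a non-parallel pivot, so exactly one of its two Farey
edges is alternating. If we reverse both of its equators we get an inessential letter, and we change the shadow
of the alternating equator only. \endpf

So a word has a shadow, which is a path in $\cT$ with labelled edges. Consider a reduced word for $K$. At an
alternating edge crossed by $\gamma$, exactly one of the two adjacent letters is essential. These crossings trace
a line $\lambda$ in $\cT$. At an alternating corner, either both adjacent letters are essential, so that the shadow
backtracks, or neither is. We call the corner {\em positive} or {\em negative} accordingly. Its sign depends only
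on its own equator, and changes when that equator is reversed. Let $m$ be the number of alternating corners of
$\gamma$. None of them is in a tail.

A word is {\em efficient} if its shadow never backtracks. For any word $W$ for $K$, let $2P(W)$ be the number of
edges by which its shadow is longer than $\lambda$. For a reduced word, $P(W)$ is the number of positive corners.
The two sides of (R2) contain the same letters, so if Lemma \ref{lemma:destab} turns $V$ into $S_+^aS_-^bW$, then
\begin{equation}
\label{eq:P}
P(V)=a+P(W).
\end{equation}

\begin{lemma}
\label{lemma:realize}
{\bf (The realization lemma):} An initial part of a reduced word with no positive corner can be continued to an
efficient reduced word for $K$, with either of the two possible labels prescribed on each remaining edge of
$\lambda$. The same holds for final parts.
\end{lemma}

\pf Of the two letters that lead to a given alternating edge, exactly one is inessential. Always choose it. If the
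edge is a corner, it is then negative. If it is crossed, both letters that leave it are essential and their labels
differ. \endpf

\np {\bf Using a stabilization:} Consider $S_+^aS_-^bW$ with $W$ reduced and $a+b\ge1$. We regard the stabilizations
as a {\em stock} of $a$ plus signs and $b$ minus signs. Let $P$ and $Q$ be the total numbers of plus and minus signs
in the stock and at the alternating corners. The next two moves preserve the marked knot, $P$ and $Q$.

\np {\em Swap.} If the stock contains a sign $s$ and an alternating corner has sign $-s$, we may exchange these signs,
reversing the equator at the corner and no other. To see this, let $U,U'$ be the two products of two letters that lead
through the corner from the preceding equator to the following one. Let $X$ be the letter that leads back. Its pivot is
parallel, so it is inessential. The products $UX$ and $XU'$ preserve the equator, so they are full turns. Their signs are
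the signs of the corner in $U$ and in $U'$. The swap is the identity $(UX)U'=U(XU')$.

\np {\em Switch.} Let $X_{zw}$ lead from the equator $\Gamma_{j-1}$, of cyclic order $(x,y,z,w)$, to $\Gamma_j$. If the
stock contains the sign of $F_x$ or of $\bar F_y$, we may reverse $\Gamma_j$ without changing any earlier equator. To see
this, insert that full turn and use the first line of (\ref{eq:delta}) to get $X_{xy}\Delta$. Move $\Delta$ to the right
until the second line of (\ref{eq:delta}) applies; a tail move ensures that it will. Return the resulting full turn to the
stock. The new word has the length of $\gamma$, so it is reduced, and $P$ is preserved by (\ref{eq:P}).

Thus a switch can use either sign if the pivot is parallel. It needs a plus sign if $x$ is a $p$ and $y$ is an $n$, and a
minus sign if $x$ is an $n$ and $y$ is a $p$.

\begin{lemma}
\label{lemma:both}
{\bf (The two-sign lemma):} Two marked knots $S_+^aS_-^bW$ and $S_+^{a'}S_-^{b'}W'$ with nonempty stocks are equal if they
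have the same $P>0$ and the same $Q>0$.
\end{lemma}

\pf After a tail move, $W$ and $W'$ agree far to the left. Let $\Gamma_j$ be the first equator of $W$ that differs from that
of $W'$. We will reverse it and keep all earlier equators. Repeating this, we make the words agree up to a spoke of the upper
tail. They then differ by a tail move, and the stocks agree because $P$ and $Q$ do.

\np {\bf Case 1:} $\Gamma_j$ is at an alternating corner, of sign $-s$. In $W'$ that corner has sign $s$. The totals agree, so
$s$ occurs in the stock of $W$ or at a later corner. In the latter case a swap brings it into the stock, if it is not there
already. Now swap at $\Gamma_j$.

\np {\bf Case 2:} $\Gamma_j$ is not at an alternating corner. Let $s$ be a sign that allows us to switch $\Gamma_j$. Since
$P,Q>0$, it occurs somewhere. If it is in the stock, switch. If it is at a corner $\Gamma_i$ with $i\ne j-1$, swap it into the
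stock and switch. When $i<j$ we must then restore $\Gamma_i$. Comparing totals with $W'$ shows that $s$ occurs in the stock or
at a corner after $\Gamma_j$, so one or two swaps do this.

The remaining possibility is that $s$ occurs only at the corner $\Gamma_{j-1}$. Then $\Gamma_j$ is not at a corner, so the
letters on its two sides have the same pivot. If their pairs are complementary, (R1) reverses $\Gamma_j$ alone. If not, swap at
$\Gamma_{j-1}$, which makes them complementary. Then apply (R1) and swap back. \endpf

We can now compute the classical invariants. If reduced words $W,W'$ have $e,e'$ positive corners, Lemma \ref{lemma:both} gives
$S_+^{e'+1}S_-^{e+1}W=S_+^{e+1}S_-^{e'+1}W'$. So all reduced words have the same $\tb$, which is the maximum $\overline{\tb}$ by
Lemma \ref{lemma:destab}, and $\rot(W)-2e$ is constant. Every $e$ from $0$ to $m$ occurs, and reversing the coorientation of the
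contact structure negates $\rot$. Hence $\rot(W)=2e-m$. For $S_+^aS_-^bW$, with $a,b\ge 0$, we get
\begin{equation}
\label{eq:classical}
\tb-\rot=\overline{\tb}+m-2P,\qquad \tb+\rot=\overline{\tb}+m-2Q.
\end{equation}
In particular, {\em a word for $K$ is reduced exactly when $\tb$ is maximal, and efficient exactly when $\slk$ is maximal.} The
second statement uses (\ref{eq:P}).

\section{Part Two of the TBT.}
\label{section:II}

We now show that words which our moves do not relate give different knots. Let us first say what the moves should be for shadows.

Consider a path in $\cT$ that does not backtrack. A {\em chain} is a maximal sequence of consecutive edges in which the Farey edges
crossed by any two neighbors have an end in common. Along a chain the slopes on the right all have the same class, so the same two
labels are available on each edge. Two efficient words with the same shadow path are {\em shadow equivalent} if, on every finite
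chain, they use each label the same number of times. There is no condition on the infinite chains, which contain the tails.

\subsection{Disjoint bypasses.}

\begin{lemma}
\label{lemma:commute}
{\bf (The commutation lemma):} Let a layer be made by bypasses along disjoint arcs $\alpha$ and $\beta$. Let $V$ and $V'$ be the
products of letters obtained from the two orders of attachment.
\begin{enumerate}
\item If every product of letters giving this layer is reduced, then $V$ and $V'$ are related by {\rm (R1)} and {\rm (R3)}.
\item If every such product is efficient, then the labels of $V$ and $V'$ differ by permutations within chains.
\end{enumerate}
\end{lemma}

\pf We first reduce to slides. Let $I,J$ be the segments of $\alpha$. Since the arcs are disjoint, $\beta_0\in J$ if and only if
$\beta_+\in J$, and $\beta_0\in I$ if and only if $\beta_-\in I$. So if $\beta$ meets both segments, then $\beta_+\in I$,
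$\beta_-\in J$, and $\beta_0$ is in neither. In that case attaching $\alpha$ reverses the cyclic order of the three points of
$\beta$, which contradicts tightness. Hence one segment of $\alpha$ misses $\beta$, and likewise one segment of $\beta$ misses
$\alpha$. Apply Lemma \ref{lemma:slide} to these two segments. We obtain slides of distinct punctures along disjoint chords, and
we can commute them two at a time. So we may assume that $\alpha$ is a slide of $x$ and $\beta$ is a slide of $y\ne x$.

We claim that $V$ and $V'$ contain each letter, as an ordered pair, equally often. This is clear for letters that involve a puncture
other than $x,y$. If both slides go in the same direction, their chords are disjoint chords of one disc. Then $x$ slides over the
starting point of $y$ exactly when it slides over the end point of $y$, and vice versa. If $x$ goes forward and $y$ backward, every
letter involving both is $X_{xy}$. Their number is determined by the initial and final positions of $x$ and $y$ in the universal cover
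of the equator. This proves the claim.

In (1) neither slide is a full turn. So $V$ and $V'$ have at most four letters, and they follow the same path. Call a maximal string of
letters with one pivot a {\em run}. If there are at most two runs, they have different classes, and the claim shows that $V$ and $V'$
differ by (R1). Otherwise $V=eff'e'$ as unordered pairs, where $e,e'$ have one class and $f,f'$ have another. If $V'$ also begins with $e$,
it differs from $V$ by at most (R1). If not, then $e'=\bar e$, and the equators after the first letters are opposite. Were $f'=\bar f$, the
middle letters of $V'$ would be those of $V$ with each ordered pair reversed, against the claim. So $f'=f$, and we have (R3).

In (2), a slide with two essential letters is a full turn, or is completed to one by an inessential letter. Its shadow would backtrack. So
each slide has at most one essential letter. If it has one, it has at most one other letter, and that letter has a parallel pivot. By the
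claim, we need only show that two essential letters, separated by $r\le2$ letters with parallel pivot, lie in one chain.

If the first of them ends on an alternating edge, then $r=0$ and the second crosses the same edge, which is a backtrack. So the first leads
from an alternating edge $\{u,u'\}$ to $\{u,v\}$, with $v$ parallel. Turning about $v$ takes $\{u,v\}$ to $\{u',v\}$ and then to some
$\{u'',v\}$. For $r=0$ the second essential letter has pivot $u$. For $r=1$ it leads back to $\{u,u'\}$, which is again a backtrack. For
$r=2$ it leads to $\{u',u''\}$. So the two edges that are crossed have an end in common. \endpf

\subsection{Tangles close to a cap.}

From now on we treat two situations at once. In the {\em Legendrian case} a tangle or marked knot is {\em minimal} if all of its words are
reduced, and $\sim$ means equivalent. In the {\em transverse case} it is {\em minimal} if all of its words are efficient, and $\sim$ means shadow
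equivalent. In both cases a tangle obtained from a minimal one by removing a layer is minimal, and $\sim$ is preserved when we append the same
letters to two words.

\begin{lemma}
\label{lemma:small}
{\bf (The small tangle lemma):} Let $T$ be a minimal lower tangle whose equator meets some curve of slope $d_-$ in at most $8$ points. Then
$W\sim W'$ for any two words for $T$.
\end{lemma}

\pf Choose coordinates with $d_-=\infty$ in which the tail moves towards larger integers. Call a letter a {\em bridge letter} if its two punctures
are the ends of a lower bridge. These are the letters whose pivot has even denominator. By Lemma \ref{lemma:cap}(2), $W$ and $W'$ contain the same
bridge letters.

\np {\bf The Legendrian case:} After an integer translation, the Farey edge of $T$ lies on one of the two paths
\begin{gather*}
\{\infty,0\}\to\{0,1\}\to\{0,\tfrac12\}\to\{0,\tfrac13\},\\
\{0,\tfrac12\}\to\{\tfrac12,1\}\to\{\tfrac12,\tfrac23\}\to\{\tfrac23,1\},
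\end{gather*}
and is not $\{\frac12,\frac23\}$. The run with pivot $0$ begins with the letter that enters the spoke $\{\infty,0\}$. A tail move replaces this letter
by the complementary one and keeps all later equators, and (R1) permutes the pairs in the run. So the equators before the end of this run can be changed
at will. This settles the first path.

If the edge is $\{\frac12,1\}$, one more letter follows the run. It is a bridge letter, so it is the same in both words. If the edge is $\{\frac23,1\}$,
the run is followed by two bridge letters and one more letter. An arrow and an ordered pair determine the equators at both ends. So we need only consider
the case where the bridge letters of $W$ and $W'$ come in opposite orders. If their pairs are complementary, use (R1). If they are $X_{xy}X_{yx}$ and
$X_{yx}X_{xy}$, make the last letter of the run complementary to the last letter of the word, and use (R3).

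\np {\bf The transverse case:} If the Farey edge is $\{u,v\}$, the shadow is $u$, $v$ or a vertex opposite the edge. So its denominator is at most $4$,
and it is odd because $\infty$ is not parallel. If the shadow is an integer, the whole shadow path is one infinite chain and there is nothing to prove.
Otherwise it is $k\pm\frac23$ for a parallel integer $k$. The shadow path reaches $k$ across $\{\infty,k-1\}$ and has one more edge. For $k-\frac23$ this
edge crosses $\{k-1,k-\frac12\}$, so it belongs to the infinite chain. For $k+\frac23$ it crosses $\{k+\frac12,k+1\}$ with pivot $k+\frac12$. It then comes
from the only essential bridge letter in the word, so its label is determined by $T$. \endpf

\subsection{Peeling a compressing disc.}

\begin{proposition}
\label{prop:tangle}
If $W$ and $W'$ are words for the same minimal tangle, then $W\sim W'$.
\end{proposition}

\pf We prove the following by induction on $k$: for every minimal lower tangle $T$, all words that come from curves meeting the equator in at most $2k$
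points lie in one class. For $k\le4$ this is Lemma \ref{lemma:small}. Let $k\ge5$, let $\delta$ meet the equator in $2k$ points, and let $D$ be a convex disc
bounded by $\delta$. It has $k$ dividing arcs. By induction, the class of the word that we read off depends only on the first bypass that we peel. We remove the
choices in three steps.

\np {\bf The outermost arc.} Call two outermost arcs of $D$ {\em adjacent} if an end of one is next to an end of the other along $\delta$. If they are not adjacent,
their bypasses are disjoint. We can then peel both, in either order, and reach the same tangle. By Lemma \ref{lemma:commute} the two arcs give the same class.

Adjacency is a subgraph of a cycle on the outermost arcs. Its complement is connected unless there are at most four outermost arcs and their ends are all consecutive
along $\delta$. In that event any remaining ends would be matched among themselves, and would produce another outermost arc. So there would be no remaining ends, and
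$k\le4$. Since $k\ge5$, all outermost arcs of $D$ give the same class.

\np {\bf The disc.} Any two discs in $B_--K$ with boundary $\delta$ are isotopic. By (C3) it is enough to compare $D$ with a disc $D'$ obtained from it by one bypass.
The attaching arc meets at most three dividing arcs of $D$. Any other dividing arc cuts off a subdisc that misses the attaching arc, and this subdisc contains an outermost
arc. The bypass given by that outermost arc can be chosen disjoint from the attaching arc, so it lies in both $D$ and $D'$. Peel it first.

\np {\bf The curve.} Suppose $\delta$ does not meet the equator minimally. Then there is an innermost bigon between them that contains no puncture. Extend its side on
$\delta$ to the next point of the equator. For one of the two directions of extension we get the attaching arc of a trivial bypass from below. By (C1) this bypass exists in a
collar of $S$, and we may choose $D$ to contain it. Peeling it contributes no letters, and leaves $T$ together with a curve that meets the equator in $2k-2$ points. If instead
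$\delta$ meets the equator minimally, its position is unique up to isotopy, and no curve meets the equator in fewer points. This completes the induction.

\medskip
So $T$ has a well-defined class $[T]$. Suppose that $T$ is a tangle $T_1$ followed by a letter $X$. Then $T$ contains a bypass from below whose removal leaves $T_1$. Choose
$\delta$ to contain its attaching arc, and choose a convex disc $D$ that contains the bypass. Peeling it first shows that $[T]=[T_1]X$. For a cap, $[T]$ is the class of its tail.
Adding one letter at a time, we see that every word for $T$ lies in $[T]$. \endpf

\begin{proposition}
\label{prop:knot}
Let $W$ and $W'$ be words for the same marked knot. If $\tb$ is maximal, they are equivalent. If $\slk$ is maximal, they are shadow equivalent.
\end{proposition}

\pf By the end of Section \ref{section:I} the marked knot is minimal, in the respective sense. So every convex bridge sphere cuts it into minimal tangles $T_-$ and $T_+$, and by
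Proposition \ref{prop:tangle} the class $[T_-][T_+]$ is defined. The words $W$ and $W'$ give two convex bridge spheres, whose classes are those of $W$ and $W'$. Since the marked knots
are equal, these spheres are isotopic as parametrized spheres. By (C3) we may assume that they differ by a single bypass, with letters $V$. The two decompositions are then $(T_-V,T_+)$
and $(T_-,VT_+)$, and both give the class $[T_-]V[T_+]$. \endpf

\section{Proof of the Two-Bridge Theorem.}
\label{section:main}

We need two more lemmas. The first is a converse to the transverse half of Proposition \ref{prop:knot}.

\begin{lemma}
\label{lemma:one}
{\bf (The one-sign lemma):} If $W$ and $W'$ are reduced, efficient and shadow equivalent words for $K$, then $S_-W=S_-W'$.
\end{lemma}

\pf By Lemma \ref{lemma:realize}, tail moves let us choose the labels in the lower tails freely. So we can arrange the following, for some non-alternating spoke far out in the lower tail.
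The two words agree up to that spoke, and after it they use each label equally often on every chain except the last. (The letter leaving that spoke has a parallel pivot, so the equator there
can be chosen without affecting labels.) Call two efficient reduced words with these properties {\em matched}.

We show that $S_-W=S_-W'$ for matched words, by downward induction on the first position $j$ at which their equators differ. If $j$ is beyond a spoke of the upper tail, a tail move suffices.
Otherwise let $(x,y,z,w)$ be the cyclic order at position $j-1$, so that the next letters of the two words are $X_{xy}$ and $X_{zw}$.

Suppose one of these can be switched with a minus sign. Do so. Since $P=0$, the sign returned to the stock is minus. A switch consists of inserting and removing inessential letters, moves (R2),
and an upper tail move. By Lemma \ref{lemma:commute}(2) the words are still matched. They now agree at $j$, and the induction applies.

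Otherwise $x,z$ are $p$'s and $y,w$ are $n$'s. Both letters are essential, and they put different labels $e$ and $\bar e$ on one edge of $\lambda$. Since the words are matched, the next edge of
$\lambda$ is in the same chain. If the two Farey edges share their right end, the next arrow of $\gamma$ has the same pivot. If they share their left end, $\gamma$ continues with two arrows about a
parallel slope, and then one whose pivot has the class of $e$. Accordingly, continue the common initial part of $W$ and $W'$ by
\[
e\bar e\ \text{ and }\ \bar ee,\qquad\text{or by}\qquad eff\bar e\ \text{ and }\ \bar effe .
\]
In each product the letters on $e$ and $\bar e$ are $X_{xy}$ and $X_{zw}$, so they are essential. By Lemma \ref{lemma:realize} we can give the two products a common continuation, obtaining words $V$
and $V'$ that are matched with $W$ and $W'$ and agree with them, respectively, at $j$. By induction $S_-W=S_-V$ and $S_-W'=S_-V'$. Finally $V=V'$ by (R1) or (R3). \endpf

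\begin{lemma}
\label{lemma:count}
{\bf (The counting lemma):} We have $m=M$, and there are exactly $N$ shadow equivalence classes of efficient words for $K$.
\end{lemma}

\pf The plumbing corresponds to an edge path $d_-=u_0,u_1,\dots,u_{2g+1}=d_+$ in the Farey graph that turns across $2|a_i|$ triangles at $u_i$ \cite{HT}. The sign of $a_i$ determines the side of $\gamma$ on
which $u_i$ lies. The slopes $u_0$ and $u_{2g+1}$ lie on the left. The $u_i$ alternate between the classes of $d_-$ and $d_+$, so none is parallel, and only consecutive ones are Farey neighbors.

Every Farey edge crossed by $\gamma$ has some $u_i$ as an end. For $1\le i\le2g$, the crossed edges at $u_i$ are of two kinds. There are the $2|a_i|-1$ edges inside the turn, of which $|a_i|-1$ are alternating.
There are also the alternating edges $\{u_i,u_{i\pm1}\}$, each of which is crossed exactly when its ends are on opposite sides.

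An alternating corner is the uncrossed side of a triangle whose third vertex is parallel and on the left. The other two sides are crossed, so the corner is an edge $\{u_i,u_{i+1}\}$ with both ends on the right.
Conversely every such edge is a corner. For the right-handed trefoil $(1,1)$, the only rotation number at maximal $\tb$ is $0$ \cite{EH1}, so $m=0$. Therefore the right side is the one with $a_i<0$, and $m=M$.

If the Farey edges crossed by two consecutive edges of $\lambda$ share an end $u$, then the edge crossed between them joins $u$ to a parallel slope. So $u$ is one of the $u_i$. Hence the chains correspond to the maximal
stretches of $u_0,\dots,u_{2g+1}$ along which the side alternates. The stretch containing $u_0$ absorbs the first block exactly when $a_1<0$, and similarly at the other end. So the finite chains correspond to the remaining
blocks. A block with $r$ terms and weight $h$ gives
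\[
\sum(|a_i|-1)+(r-1)=h-1
\]
edges, possibly none. A given label can be used on them any number of times from $0$ to $h-1$. By Lemma \ref{lemma:realize} all $N$ combinations occur. \endpf

\begin{theorem}
{\bf (The Two-Bridge Theorem):} Statements {\rm (1)}, {\rm (2)} and {\rm (3)} of the TBT hold for every two-bridge knot.
\end{theorem}

\pf We begin with (2). By Lemma \ref{lemma:destab} every marked knot is a stabilization of one given by a reduced word. These have maximal $\tb$, and their rotation numbers are $2e-M$ for $0\le e\le M$. Equivalent reduced words
give the same marked knot, and the converse is Proposition \ref{prop:knot}. So $\Omega$ is the set of marked knots with maximal $\tb$. Now divide by $\Sym$.

For (1), represent a transverse knot by $S_+^aS_-^bW$, with $W$ reduced and $b\ge1$. By (\ref{eq:classical}), its $\slk$ is $2P$ below the maximum. If two transverse knots have the same $P>0$, we can add negative stabilizations
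until they have the same $Q>0$. By Lemma \ref{lemma:both} they are equal. In particular each is a stabilization of one with maximal $\slk$.

Now let $P=0$. Inserting $S_-$ does not change the shadow of a word. So by Proposition \ref{prop:knot} and Lemma \ref{lemma:one}, marked knots with maximal $\slk$, modulo $S_-$, correspond exactly to shadow equivalence classes. By Lemma
\ref{lemma:count} there are $N$ of them. The involution $\iota$ exchanges the two labels on every chain, so it fixes at most one class. It therefore has $\lceil N/2\rceil$ orbits. In the palindromic case $\rho^2=\iota$, so every class not
fixed by $\iota$ lies in an orbit of size four, and there are $\lceil N/4\rceil$ orbits.

In (3), the condition is clearly necessary. Suppose it holds. The two knots have nonempty stocks, and by (\ref{eq:classical}) they have the same $P$ and $Q$. If both are positive, apply Lemma \ref{lemma:both}. If $P=0$, the knots are $S_-^bW$
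and $S_-^bW'$ with $b\ge1$. Their positive push-offs agree, so after acting by $\Sym$ the words are shadow equivalent, and we apply Lemma \ref{lemma:one}. If $Q=0$, reverse the orientations of both knots. Two-bridge knots are invertible, so this
returns us to the case $P=0$. \endpf

\noindent{\bf Proof of Corollary \ref{cor:braids}:} An arc-presentation, or grid diagram, determines a Legendrian knot of type $K$ and one of the mirror type. Its size is minus the sum of their Thurston--Bennequin numbers. Dynnikov and Prasolov
\cite{DP1} proved that any Legendrian destabilization of either knot is realized by size-preserving moves of the diagram followed by one destabilization. So by (2) we can simplify until both numbers are maximal, and then the size is minimal.

Closed braids modulo braid isotopy and exchange moves are the same as grid diagrams modulo size-preserving moves and two of the four oriented types of stabilization \cite{NT}. One of these two types acts on the Legendrian knot as $S_-$. The type that
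acts as $S_+$ is negative stabilization of the braid. If a closed braid does not have maximal $\slk$, then by (1) its Legendrian knot becomes a positive stabilization after some moves $S_-$. By \cite{DP1} the braid has a negative destabilization after
exchange moves. The same argument applies to the mirror image. The braid index is minus the average of the two self-linking numbers, so it is minimal once both are maximal. \endpf

\noindent{\bf Proof of Corollary \ref{cor:rare}:} The first statement follows from (1). The crossing number is $c=1+\sum(2h-1)$, where $h$ runs over the weights of all blocks. So the discarded blocks have total weight at most $(c+1)/2$, and there are at most
$2^{c/2}$ times a polynomial in $c$ ways to choose them. If $N\le4$, then all but at most two of the remaining blocks have weight $1$, and none has weight more than $4$. This leaves only polynomially many further choices. The number of all two-bridge knots with
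$c$ crossings is at least a constant times $2^c$ \cite{ES}. \endpf

\end{document}
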